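\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\inte}{\mathrm{int}\,}
\newtheorem{mainthm}{\sc Theorem}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{defn}[thm]{\sc Definition}

\title{Cerf's theorem for topological manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that any two topological Morse functions on a closed topological manifold of dimension at least five are joined by a path whose only accidents are births and deaths of pairs of critical points, and that such paths are dense. As a consequence, topological handle decompositions are unique up to Cerf's moves. The manifold need not be smoothable and its fundamental group is arbitrary. The main difficulty lies in dimension five, and in dimension four the theorem on paths is false.
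\end{abstract}

\section*{Introduction}

\paragraph{The setting.} Let $M$ be a topological $n$-manifold without boundary, and denote by $q_k$ a non-degenerate quadratic form of index $k$. A continuous function $f:M\to\R$ is a {\em (topological) Morse function} if every point is the center of a chart in which $f$ has one of the forms
\[
c+x_n, \qquad c+q_k(x_1,\dots,x_n).
\]
In the second case the point is a {\em critical point} of {\em index} $k$.

By a {\em path} we mean a continuous function $(p,s)\mapsto f_s(p)$ on $M\times[0,1]$ which does not depend on $s$ for $p$ outside of some compact set. We call it a {\em Cerf path} if near every $(p,s_0)$ there are coordinates $(x,s)$ on $M\times[0,1]$, with $x(p,s_0)=0$, in which $f_s$ has one of the forms
\begin{enumerate}[(i)]
\item $c(s)+x_n$;
\item $c(s)+q_k(x_1,\dots,x_n)$;
\item $c(s)+q_k(x_1,\dots,x_{n-1})+x_n^3+\lambda(s)x_n$.
\end{enumerate}
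Here $c$ and $\lambda$ are continuous and $\lambda$ is strictly monotone with $\lambda(s_0)=0$. The form (iii), which describes the birth or death of two critical points, is allowed only for $0<s_0<1$. The changes of coordinates are just homeomorphisms.

\paragraph{The main result.} On a smooth manifold, a generic smooth path between two Morse functions is a Cerf path. This is the starting point of Cerf's theory \cite{cer70}, and the reason why any two smooth handle decompositions are related by a few elementary moves. Its proof is an application of jet transversality, which has no meaning for continuous functions. Our aim is to show that the conclusion nevertheless holds in the topological category.

\begin{mainthm}
\label{main1}
Let $M$ be a topological manifold of dimension $n\geq5$, and let $f_0,f_1$ be Morse functions on $M$ that agree outside of a compact set. Then there is a Cerf path from $f_0$ to $f_1$. Moreover, every path from $f_0$ to $f_1$ is a uniform limit of Cerf paths from $f_0$ to $f_1$.
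\end{mainthm}

The bound on $n$ cannot be lowered to four: In Appendix \ref{four} we exhibit two Morse functions on $\R\mathrm{P}^4$ that are joined by no Cerf path.

Now let $W$ be a compact cobordism between closed topological manifolds. A {\em handle decomposition} of $W$ is given by finitely many disjoint bicollared hypersurfaces that cut $W$ into consecutive cobordisms, each of which is a product or a product with one handle attached.

\begin{mainthm}
\label{main2}
If $\dim W\geq5$, then any two handle decompositions of $W$ are related by finitely many of the following moves and their inverses:
\begin{enumerate}[(a)]
\item an ambient isotopy;
\item merging a product piece with an adjacent piece;
\item exchanging two consecutive handles whose attaching regions are disjoint;
\item merging two consecutive pieces whose handles form a standard cancelling pair.
\end{enumerate}
\end{mainthm}

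Theorem \ref{main1} also provides every topological pseudo-isotopy $\Phi$ of a compact manifold $V$ of dimension at least four with a Cerf graphic. Indeed, once $\Phi$ has been made level preserving near the boundary of $V\times[0,1]$, the theorem applies to the height function $t$ and to $t\circ\Phi$. We do not treat families with two or more parameters.

\paragraph{Some history.} Topological Morse functions were introduced by Morse in \cite{mor59}. Their existence, which is equivalent to that of handle decompositions, was proved by Kirby and Siebenmann for $n\geq6$, see \cite[Essay III]{ks77}, and by Quinn for $n=5$, see \cite{qui82}. A closed four-manifold has a handle decomposition only if it is smoothable.

The corresponding uniqueness question seems to have remained open, and the study of topological pseudo-isotopies has gone around it. In high dimensions, Burghelea, Lashof and Rothenberg \cite{blr75} and Pedersen \cite{ped77} reduce this study to the smooth or piecewise linear one. The closest precedent of our five-dimensional result is the work of Perron \cite{per86} and Quinn \cite{qui86}, corrected in \cite{gghkp}, who use one-parameter families of handles in order to show that pseudo-isotopy implies isotopy for simply connected four-manifolds. We shall use their theorem. For general fundamental groups, Galvin and Nonino \cite{gn25} have defined topological Hatcher--Wagoner invariants in dimension four, and for good groups they realize them by explicit families of topological handle decompositions. They point out that a topological Cerf theory is missing from the literature, and they make no claim that their families are generic. Irmer \cite{irm25} also lists deformability among the properties that topological Morse functions are not known to share with smooth ones, and constructs some continuous families of them.

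For $n\geq6$ our argument needs only tools that were available in \cite{ks77}, although we know no reference for the statement. The case $n=5$ is of a different nature. Here the regular levels are four-manifolds, which need not be smoothable, and the product structure theorem fails.

\paragraph{A proof based on smoothing away from vertical segments.} The main step is a {\em local smoothing theorem}: If an open subset of $M$ carries a smooth structure, then any Morse function can be deformed through a small Cerf path until it is a smooth Morse function near a given compact subset, with no change where it was already smooth. Granted this, we make $f_0$ and $f_1$ agree on one chart after the other by the smooth theory (Section \ref{finalsec}).

For $n\geq6$ the local smoothing is achieved by an isotopy. For $n=5$ this is impossible in general, and new critical points must be created. We show in Section \ref{vertsec} that an isotopy does make the function smooth away from finitely many short segments that are transverse to the levels. In Section \ref{locsec} we enclose these segments in boxes on which the function is a coordinate, and inside each box we replace it by another Morse function with the required smoothness. It remains to join the old function to the new one. This is a problem on $\R^5$, in which the fundamental group of $M$ no longer appears. We solve it in Section \ref{boxsec}: The middle level of an ordered Morse function on $\R^5$ is simply connected, births stabilize it by copies of $S^2\times S^2$, and so the theorems of Wall, Perron and Quinn apply.

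Smoothing a four-dimensional level away from isolated points is the idea behind Quinn's existence theorem, see \cite[Chapters 8 and 9]{fq90}. The scheme of using an $h$-principle for open manifolds and treating top-dimensional balls separately appears in a general form in Kupers' paper \cite{kup19}.

\tableofcontents

\section{Adapted smoothings and deformations}

Manifolds are separable and metrizable, and have no boundary unless we say otherwise. ``Near a set'' means on some neighborhood of it. Isotopies start at the identity. An isotopy or a path is {\em supported in} an open set $V$ if it is stationary outside of a compact subset of $V$, and all of them are assumed to have compact support. Isotopies act on smooth structures, or {\em smoothings}, by pull-back. An isotopy is {\em small} if it moves points by a small amount in a given metric.

\begin{defn}
A smoothing of an open set is {\em adapted} to a function $f$ if it makes $f$ a smooth Morse function on this set.
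\end{defn}

\begin{defn}
An {\em elementary path} starting at the Morse function $f$ is either a path $f\circ h_s$, where $h_s$ is an isotopy, or a path that is supported in an open set $U$ and is a generic smooth path between smooth Morse functions for some smoothing of $U$. A {\em deformation} is a finite concatenation of elementary paths.
\end{defn}

Here ``generic'' means that the path has the local forms (i)--(iii) in smooth coordinates, with at most one birth or death at a time. We let a concatenation pause near each junction, so that every deformation is a Cerf path. Deformations can be reversed. From the smooth theory we need only the following fact, see \cite{cer70}.
\begin{enumerate}
\item[(C)] If a smoothing of $U$ is adapted to two Morse functions that agree outside of a compact subset of $U$, then they are joined by an elementary path which is supported in $U$ and is arbitrarily close to the linear one.
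\end{enumerate}

\begin{lem}
\label{extend}
Let $\Sigma$ be a smoothing of a manifold $V$, let $F\subset V$ be closed, and let $I$ be an open interval. Let $u:V'\to I$ be a Morse function on an open neighborhood $V'$ of $F$, such that $\Sigma$ is adapted to $u$ on $V'\setminus F$. Then there is a Morse function $g:V\to I$ that agrees with $u$ near $F$ and to which $\Sigma$ is adapted on $V\setminus F$.
\end{lem}

\begin{proof}
Take $c\in I$ and a smooth function $\chi:V\to[0,1]$ that equals 1 near $F$ and has support in $V'$. The function $\chi u+(1-\chi)c$ is smooth on $V\setminus F$. A small smooth perturbation that vanishes near $F$ removes its degenerate critical points.
\end{proof}

\section{First properties of topological Morse functions}

A {\em submersion} is a map that is locally a projection. We allow its fibers to be manifolds with boundary. We shall use two results of Siebenmann, see \cite[Section 6]{sie72} and \cite[Essay II, \S1]{ks77}.
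\begin{enumerate}[(S-1)]
\item A proper submersion onto a product of intervals is a trivial bundle. Over an interval, any trivialization of the boundaries of the fibers extends, by means of a collar, to the whole bundle.
\item If $f:U\to\R$ is a submersion, then $U$ has a one-dimensional foliation transverse to the levels: In suitable local charts, $f$ is the last coordinate and the leaves are parallel to the last axis.
\end{enumerate}

We recall the model of an elementary cobordism from \cite[\S3]{mil65}. Fix $a<c<b$, consider the function $q(y,z)=c-|y|^2+|z|^2$ on $\R^k\times\R^{n-k}$, and set
\[
L_r:=\{(y,z)\mid a\leq q(y,z)\leq b,\ |y||z|<r\}.
\]
The {\em bottom} $L_r\cap\{q=a\}$ is a copy of $S^{k-1}\times\R^{n-k}$, whose core is the {\em attaching sphere} $\mathsf{S}$. Similarly, the {\em top} is a product neighborhood of the {\em belt sphere} $S^{n-k-1}$. The product $|y||z|$ is constant on the gradient lines of $q$, and those on which it is positive run from the bottom to the top. Let $\varphi$ be an open embedding of the bottom into the interior of an $(n-1)$-manifold $N$. We define
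\[
E(N,\varphi):=\bigl((N\setminus\varphi(\mathsf{S}))\times[a,b]\bigr)\cup L_r,
\]
where the gradient line starting at a point $w\notin\mathsf{S}$ of the bottom is identified with $\{\varphi(w)\}\times[a,b]$. The projection onto $[a,b]$ and $q$ fit together to a Morse function on $E(N,\varphi)$. Nothing changes if $r$ is decreased.

\begin{lem}
\label{model}
Let $f:W\to[a,b]$ be a Morse function on a compact cobordism from $N=f^{-1}(a)$ to $f^{-1}(b)$, possibly with a side $\partial N\times[a,b]$ near which $f$ is a projection. If $f$ has exactly one critical point, which is interior, then $(W,f)$ is homeomorphic to some $E(N,\varphi)$, relative to $N$ and to the side.
\end{lem}

\begin{proof}
Suppose first that $b-a$ and $r$ are so small that the closure of $L_{2r}$ lies in a chart in which $f=q$. The restriction of $f$ to $W\setminus L_r$ is a proper submersion. The boundaries of its fibers are trivialized by the side and by the gradient lines in $\{|y||z|=r\}$. We extend this trivialization by (S-1), and together with the gradient lines in $L_r$ it gives the required homeomorphism. In the general case, we apply this to a small interval around the critical value and use (S-1) over the two remaining intervals.
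\end{proof}

Conversely, by stacking the models $E(N,\varphi)$ one turns a handle decomposition into a Morse function, see \cite[Essay III, \S3]{ks77}. In dimensions four and five we shall need the following theorems of Quinn, see \cite{qui82} and \cite[8.1, 8.2, 9.1]{fq90}.
\begin{enumerate}[(Q-1)]
\item A four-manifold without compact components is smoothable.
\item Let $\varphi$ be an open embedding of $S^j\times\R^{4-j}$, $j\leq1$, into a smooth four-manifold. After an isotopy of the latter, $\varphi$ is a diffeomorphism near $S^j\times\{0\}$.
\item Every compact five-manifold with boundary has a handle decomposition, and hence a Morse function having the boundary as its highest level, which is regular.
\end{enumerate}

\section{Morse functions on $\R^5$ that are linear at infinity}
\label{boxsec}

Denote by $t$ the last coordinate of $\R^5=\R^4\times\R$. This section is devoted to the following special case of the first assertion of Theorem \ref{main1}.

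\begin{thm}
\label{box}
Let $g:\R^5\to\R$ be a Morse function that agrees with $t$ outside of a compact set. Then there is a deformation from $g$ to $t$.
\end{thm}

If $K\subset\R^4$ is a large closed ball, then $g$ is proper on $K\times\R$, so (S-1) and Lemma \ref{model} apply. All the product structures and smoothings in this section are understood to be the Euclidean ones outside of $K\times\R$, for some $K$. Our aim is to deform $g$ until it has an adapted smoothing.

\begin{lem}
\label{order}
After a deformation, $g$ has distinct critical values and there is a regular value $d$ such that the critical points of index at most 2 lie below $d$, while those of index at least 3 lie above $d$.
\end{lem}

\begin{proof}
We separate the critical values by adding small bump functions in Morse charts, using (C). Suppose that $p$ and $p'$ are consecutive critical points, with $g(p)<g(p')$, such that $p$ has index at least 3 and $p'$ has index at most 2. It is enough to show that their order can be reversed.

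Choose regular values $a<g(p)<e<e'<g(p')<b$ with no other critical value in $[a,b]$. We apply Lemma \ref{model} over $[a,e]$ and $[e',b]$, and identify $g^{-1}([e,e'])$ with $N\times[e,e']$. The belt sphere of $p$ and the attaching sphere of $p'$ are then spheres of dimension at most one in $N$, with product neighborhoods. An isotopy of $N$ moves one off the other. Indeed, by (Q-1) we can smooth $N$ away from a finite set that misses both, by (Q-2) each of them is isotopic to a smooth sphere, and smooth general position applies. We absorb this isotopy into the identification with $N\times[e,e']$.

For $r$ small, the top of the piece $L_r$ around $p$ now misses the attaching sphere of $p'$. By following the product structures, we can therefore extend this piece up to the level $b$. We obtain an embedded copy of the set $L_r$ associated with the interval $[a,b]$, on which $g=q$.

Let $\beta$ be a smooth function with compact support in $(a,b)$ which is constant near $g(p)$ and satisfies $1+\beta'>0$ and $g(p)+\beta(g(p))>g(p')$. Let $\mu:[0,r^2)\to[0,1]$ be smooth, compactly supported and equal to 1 near 0. On $L_r$ we replace $g$ by
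\[
q+\mu(|y|^2|z|^2)\,\beta(q).
\]
The derivative of this function along $\nabla q$ is $(1+\mu\beta')|\nabla q|^2$, so $p$ is its only critical point in $L_r$, and it now lies above $p'$. By (C), this change is realized by an elementary path.
\end{proof}

\begin{lem}
\label{glue}
Let $[a,b]$ consist of regular values and identify a neighborhood of $g^{-1}([a,b])$ with the product of $N$ and an interval. Let $\Theta_a$ and $\Theta_b$ be adapted smoothings near the levels $a$ and $b$. If the smoothings $\sigma_a$ and $\sigma_b$ that they induce on $N$ are isotopic, then they extend to an adapted smoothing near $g^{-1}([a,b])$.
\end{lem}

\begin{proof}
By integrating a smooth vector field transverse to the levels, we see that for $\tau$ near $a$ the smoothing $\Theta_a$ is the image of $\sigma_a\times\R$ under a map $(x,\tau)\mapsto(h_\tau(x),\tau)$. Here the $h_\tau$ are compactly supported homeomorphisms of $N$ and $h_a$ is the identity. Similarly, for $\tau$ near $b$ the smoothing $\Theta_b$ is the image of $\sigma_a\times\R$ under such a map, where now $h_b$ carries $\sigma_a$ to $\sigma_b$ and is isotopic to the identity. We extend $h_\tau$ to a path of homeomorphisms for $\tau\in[a,b]$, and take the image of $\sigma_a\times\R$.
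\end{proof}

\begin{lem}
\label{half}
If $g$ and $d$ are as in Lemma \ref{order}, then there are adapted smoothings $\Theta_-$ near $\{g\leq d\}$ and $\Theta_+$ near $\{g\geq d\}$ which are Euclidean outside of a compact set.
\end{lem}

\begin{proof}
We start with the Euclidean smoothing on a very low sublevel and move upwards. Around the next critical value, $g$ has the form $E(N,\varphi)$, with an attaching sphere of dimension at most one. By means of a product structure, the smoothing built so far induces a smoothing $\sigma$ of $N$. By (Q-2), $\sigma$ is isotopic to a smoothing $\sigma'$ for which $\varphi$ is smooth, once $r$ has been decreased. The product smoothing given by $\sigma'$ and the Euclidean one on $L_r$ then define an adapted smoothing of $E(N,\varphi)$, and Lemma \ref{glue} joins it to the previous one. After finitely many steps we obtain $\Theta_-$. The same argument for $-g$ gives $\Theta_+$.
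\end{proof}

The next lemma is a known form of stable smoothing, compare \cite[8.6]{fq90}. It is essential that it yields an isotopy, and not just a pseudo-isotopy.

\begin{lem}
\label{stable}
Let $N$ be a connected and simply connected four-manifold which is identified with $\R^4$ outside of a compact set, and let $\sigma_-,\sigma_+$ be smoothings of $N$ that are Euclidean there. After connected sum with sufficiently many copies of $S^2\times S^2$, performed in the Euclidean region, $\sigma_-$ and $\sigma_+$ are isotopic.
\end{lem}

\begin{proof}
By adding a point at infinity we get two closed simply connected smooth manifolds with the same intersection form. By \cite[Theorems 2 and 3]{wal64b}, after enough stabilizations there is an orientation preserving diffeomorphism between them. By \cite[Theorem 2]{wal64a}, after two more stabilizations every automorphism of the form is induced by a diffeomorphism. So we may assume that our diffeomorphism, seen as a homeomorphism of the common underlying manifold, is the identity on $H_2$. By the disk theorem, we may also assume that it is the identity on a ball around infinity.

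A homeomorphism of a compact simply connected four-manifold with boundary $S^3$ that is the identity on the boundary and on $H_2$ is isotopic to the identity relative to the boundary. This is the theorem of Perron and Quinn \cite{per86,qui86,gghkp}, in the relative form of Orson and Powell \cite[Corollary C]{op22}. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{box}]
We apply Lemmas \ref{order} and \ref{half} and set $N:=g^{-1}(d)$. The critical points of $g$ above $N$, and those of $-g$ on the other side, have index at least 3. By Lemma \ref{model}, $\R^5$ is obtained from $N$, up to homotopy, by attaching cells of dimension at least 3. Hence $N$ is connected and simply connected. Let $\sigma_\pm$ be the smoothings that $\Theta_\pm$ induce on it.

Take a small ball centered on $N$ in the region where $g=t$ and both $\Theta_\pm$ are Euclidean. In this ball we create smoothly a pair of critical points of indices 2 and 3, the first below $d$ and the second above $d$. The smoothings $\Theta_\pm$, taken to be Euclidean on the whole ball, still satisfy Lemma \ref{half}. The level $N$ changes by a surgery on a small circle, that is, by a smooth connected sum with an $S^2$-bundle over $S^2$. This bundle is $S^2\times S^2$, because a two-sided smooth hypersurface of $\R^5$ is spin.

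By Lemma \ref{stable}, after finitely many such births $\sigma_-$ and $\sigma_+$ are isotopic. We apply Lemma \ref{glue} to a small interval around $d$ and obtain a smoothing $\Theta$ of $\R^5$ which is adapted to $g$ and Euclidean outside of a compact set. Since $\pi_5(\TOP/\Or)=0$, the classification of smoothings, which is recalled as (T-1) below, shows that $\Theta$ is the pull-back of the Euclidean smoothing by the end $h_1$ of an isotopy $h_s$. The elementary path $g\circ h_s^{-1}$ ends at a smooth Morse function that agrees with $t$ outside of a compact set, and (C) joins it to $t$.
\end{proof}

\section{Smoothing away from vertical segments}
\label{vertsec}

Let $N$ be a manifold of dimension $m=n-1\geq4$, and let $t$ be the projection of $N\times\R$ onto $\R$. A pair of compact sets $A\subset B$ in $N$ is called {\em admissible} if either $m\geq5$, or $m=4$ and no component of $N\setminus A$ is contained in $B$. Let $J\subset\R$ be a compact interval or a point, with $\partial J=\emptyset$ in the latter case, and set
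\begin{equation}
\label{Z}
Z:=(A\times J)\cup(B\times\partial J).
\end{equation}
A smoothing of an open subset of $N\times\R$ determines a lift of the stable tangent microbundle from $B\TOP$ to $B\Or$, which we call its {\em stable lift}. If it is adapted to $t$, then it is a sliced family of smoothings in the sense of \cite{ks77}. In this case the tangent spaces of the levels determine a lift of the tangent microbundle of $N$ from $B\TOP(m)$ to $B\Or(m)$, the {\em level lift}, whose stabilization is the stable lift. We need three facts from smoothing theory.
\begin{enumerate}[(T-1)]
\item Let $\Sigma$ and $\Theta$ be smoothings of a manifold of dimension at least five that agree near a closed set $F$, and whose stable lifts are homotopic relative to a neighborhood of $F$. Let $D$ be compact and let $G\supset D\setminus F$ be open. Then an arbitrarily small isotopy supported in $G$ makes $\Sigma$ agree with $\Theta$ near $D$. See \cite[Essay IV, 10.1 and Essay I, 4.1]{ks77}. Moreover, $\pi_3(\TOP/\Or)=\Z/2$ and $\pi_i(\TOP/\Or)=0$ for all other $i\leq6$.
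\item Let $(B,A)$ be admissible. Suppose that a lift to $B\Or(m)$ is given near $B\times J$, and that near $Z$ it is the level lift of an adapted smoothing $\Sigma$. Then near $B\times J$ there is an adapted smoothing which agrees with $\Sigma$ near $Z$, and whose level lift is homotopic to the given one relative to a neighborhood of $Z$. This is the relative classification of sliced families, with at most one parameter, see \cite{las71} and \cite[Essay V]{ks77}. For $m=4$, admissibility says that no handles of index four are involved, and the statement is an instance of Gromov's $h$-principle for open manifolds \cite[2.2]{gro86}. See also \cite{lt84} and \cite[8.7]{fq90}.
\item The group $\pi_i(\TOP/\Or,\TOP(m)/\Or(m))$ vanishes for $i\leq m+1$ if $m\geq5$, see \cite[Essay V, \S5]{ks77}, and for $i\leq4$ if $m=4$, see \cite{qui82}, \cite{lt84} and \cite[8.7]{fq90}.
\end{enumerate}

\begin{lem}
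\label{admiss}
Let $(B,A)$ be admissible and let $\Sigma$ be a smoothing near $B\times J$ which is adapted to $t$ near the set $Z$ in (\ref{Z}). Then an arbitrarily small isotopy, supported in any given open set containing $(B\times J)\setminus Z$, makes $\Sigma$ adapted to $t$ near $B\times J$.
\end{lem}

\begin{proof}
We wish to extend the level lift of $\Sigma$ from a neighborhood of $Z$ to one of $B\times J$, in such a way that its stabilization is homotopic to the stable lift of $\Sigma$ relative to a neighborhood of $Z$. The obstructions lie in the \v{C}ech cohomology groups
\[
\check H^i\bigl(B\times J,Z;\pi_i(\TOP/\Or,\TOP(m)/\Or(m))\bigr),
\]
with local coefficients. For $m\geq5$ they all vanish, by (T-3) and for dimensional reasons. For $m=4$ they vanish when $i\leq4$ by (T-3). In this case, duality and admissibility give
\[
\check H^4(B,A)\cong H_0(N\setminus A,N\setminus B)=0
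\]
for arbitrary local coefficients, so they vanish also when $i\geq5$. Now (T-2) provides an adapted smoothing $\Theta$ near $B\times J$, and (T-1) makes $\Sigma$ agree with it.
\end{proof}

Any pair can be made admissible by removing a neighborhood of finitely many points. Let $A\subset B$ be compact and let $O\subset N$ be an open neighborhood of $A$. Only finitely many components of $N\setminus A$ are contained in $B$ but not in $O$, because each of them meets the compact set $B\setminus O\subset N\setminus A$. If $m=4$, a {\em set of punctures} for $(B,A,O)$ consists of one point in each of these components. If $m\geq5$, the set of punctures is empty. Notice that punctures belong to $B\setminus A$, and that each of them can be chosen freely in an open set.

\begin{cor}
\label{punct}
Let $\Omega\subset N$ be an open set that contains a set of punctures for $(B,A,O)$, and set $B':=B\setminus\Omega$. Let $\Sigma$ be a smoothing near $B'\times J$ which is adapted to $t$ near
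\[
\bigl((B'\cap O)\times J\bigr)\cup(B'\times\partial J).
\]
Then an arbitrarily small isotopy, supported in any given open set containing $(B'\setminus A)\times(J\setminus\partial J)$, makes $\Sigma$ adapted to $t$ near $B'\times J$.
\end{cor}

\begin{proof}
Add to $A$ all the components of $N\setminus A$ that are contained in $B\cap O$, and then remove $\Omega$. The result is a compact set $A'$ with $B'\cap A\subset A'\subset B'\cap O$. By Lemma \ref{admiss}, it suffices to check that $(B',A')$ is admissible when $m=4$.

Suppose that a component $Y$ of $N\setminus A'$ is contained in $B'$. A point of $Y$ lies in a component $Y_0$ of $N\setminus A$ which is not contained in $B\cap O$. Since $Y_0$ is connected and misses $A'$, we have $Y_0\subset Y\subset B\setminus\Omega$. Thus $Y_0$ is contained in $B$ but not in $O$, so it contains a puncture. This is impossible, because the punctures lie in $\Omega$.
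\end{proof}

Let $f$ be a function without critical points on an $n$-manifold $U$, $n\geq5$, and fix a foliation as in (S-2). Then $f$ is strictly monotone on each leaf. A {\em vertical segment} is a compact arc in a leaf, and its {\em height} is the length of its image under $f$.

\begin{prop}
\label{almost}
Let $\Sigma$ be a smoothing of $U$ which is adapted to $f$ near a closed set $C$. Let $D\subset U$ be compact and $\epsilon>0$. Then there is a set $S\subset U\setminus C$ with the following properties:
\begin{enumerate}[(i)]
\item $S$ is a finite union of disjoint vertical segments of height less than $\epsilon$, and is empty if $n\geq6$.
\item For every open set $\Omega\supset S$, an arbitrarily small isotopy supported in $U\setminus C$ makes $\Sigma$ adapted to $f$ near $D\setminus\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C_1$ be a closed neighborhood of $C$ near which $\Sigma$ is adapted. By compactness, there is $\delta\in(0,\epsilon/2)$ such that through every $p\in D$ there is a vertical segment on which $f$ ranges over $[f(p)-\delta,f(p)+\delta]$, and such that this segment lies in $\inte C_1$ whenever it meets $C$.

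Set $t_j:=j\delta$ and $J_j:=[t_j,t_{j+1}]$. The union of the vertical segments whose image is $J_j$ is a product $N_j\times J_j$, where $N_j$ is open in $f^{-1}(t_j)$. The leaves extend this product structure to a neighborhood, and give one also near each level. We consider the following subsets of $N_j$:
\[
\begin{split}
B_j&:=\{x\mid \{x\}\times J_j \mbox{ meets } D\},\\
A_j&:=\{x\in B_j\mid \{x\}\times J_j \mbox{ meets } C\},\\
O_j&:=\{x\mid \{x\}\times J_j\subset\inte C_1\}.
\end{split}
\]
The sets $A_j\subset B_j$ are compact, and empty for all but finitely many $j$. The set $O_j$ is an open neighborhood of $A_j$. In the level $f^{-1}(t_j)$ we consider the compact sets
\[
B^j:=f^{-1}(t_j)\cap\bigl((B_{j-1}\times J_{j-1})\cup(B_j\times J_j)\bigr),\qquad A^j:=B^j\cap C_1,
\]
and the open set $O^j\supset A^j$ of points near which $\Sigma$ is adapted.

Choose sets of punctures $P_j$ for $(B_j,A_j,O_j)$ and $P^j$ for $(B^j,A^j,O^j)$, in such a way that no two of all these punctures lie on the same leaf. Let $R_j$ be the finite set of points of $B_j$ whose leaf meets $P_j\cup P^j\cup P^{j+1}$, and define
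\[
S:=\bigcup_j R_j\times J_j.
\]
The components of $S$ are vertical segments of height at most $2\delta$, so (i) holds. The set $P_j$ misses $A_j$. The sets $P^j$ and $P^{j+1}$ miss $C_1$, which contains $A_j\times J_j$. Therefore, $S$ is disjoint from $C$.

Given $\Omega$, we choose open sets $\Omega_j\subset N_j$ with $R_j\subset\Omega_j$ and $\Omega_j\times J_j\subset\Omega$. The compact sets
\[
K_j:=(B_j\setminus\Omega_j)\times J_j
\]
cover $D\setminus\Omega$. The set $\Omega^j:=f^{-1}(t_j)\setminus(K_{j-1}\cup K_j)$ is an open neighborhood of $P^j$ in its level.

We first apply Corollary \ref{punct} to $(B^j,A^j,O^j)$, $\Omega^j$ and $J=\{t_j\}$, with support in $\{|f-t_j|<\delta/2\}\setminus C_1$. These supports are pairwise disjoint. Afterwards $\Sigma$ is adapted near the top and the bottom of every $K_j$, and still near $C_1$. Hence we can apply the corollary to $(B_j,A_j,O_j)$, $\Omega_j$ and $J=J_j$, with support in $\{t_j<f<t_{j+1}\}\setminus C$. This makes $\Sigma$ adapted near $K_j$ and does not affect it near $K_i$ for $i\neq j$. This proves (ii).
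\end{proof}

\section{The local smoothing theorem}
\label{locsec}

Here is the main result of this section.

\begin{thm}
\label{local}
Let $f$ be a Morse function on a manifold $U$ of dimension $n\geq5$, and let $\Sigma$ be a smoothing of $U$ which is adapted to $f$ near a closed set $C$. Let $D\subset U$ be compact and $\epsilon>0$. Then there is a deformation $f_s$ of $f$, supported in $U\setminus C$ and satisfying $|f_s-f|<\epsilon$, such that $\Sigma$ is adapted to its end $f_1$ near $C\cup D$.
\end{thm}

In order to prove it, we must deal with the segments that Proposition \ref{almost} leaves when $n=5$. Denote by $\D_r$ the closed ball of radius $r$ in $\R^4$. A {\em box} is a set $\Pi=\D_2\times[a,b]$ inside a chart in which $f$ is the last coordinate $t$. Its {\em core} is $\D_1\times[a,b]$, and its {\em lids} are $\D_2\times\{a\}$ and $\D_2\times\{b\}$. Since a segment may leave the region in which $f$ has been made smooth, we have to allow lids near which nothing is known.

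\begin{lem}
\label{cap}
Let $\Pi$ be a box, $D$ a closed set, and $\Sigma$ a smoothing near $\Pi$ which is adapted to $f$ near every point of $\Pi$ outside of the core. Assume that, for each lid, either $\Sigma$ is adapted near it or it is disjoint from $D$. Then there is a deformation, supported in $\inte\Pi$ and with values in $(a,b)$ there, from $f$ to a function $g$ to which $\Sigma$ is adapted near $D\cap\Pi$.
\end{lem}

\begin{proof}
It is enough to find a Morse function $g:\inte\Pi\to(a,b)$ that agrees with $t$ outside of a compact set and whose extension by $f$ has the required smoothness. Indeed, if we identify $\inte\D_2$ with $\R^4$ and use a diffeomorphism $(a,b)\to\R$ both on the last coordinate and on the target, then Theorem \ref{box} provides the deformation.

Suppose that $\Sigma$ is not adapted near the upper lid, which is then disjoint from $D$. After an affine change of $t$, we may assume that $b=3$ and that $\Pi_+:=\D_2\times[0,3]$ misses $D$ and lies in the upper third of $\Pi$. Set
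\[
K:=\D_1\times[1,3],\qquad K':=\D_1\times[2,3].
\]
Near $\Pi_+$ we choose $\Sigma$-smooth functions $\chi$ and $\psi$ with values in $[0,1]$ as follows. The function $\chi$ equals 1 near $K'$, and vanishes on $\{t\leq3/2\}$ and on $\partial\D_2\times[0,3]$. The function $\psi$ vanishes near $K$ and equals 1 on the compact set $\partial\Pi_+\setminus\inte\{\chi=1\}$, which is disjoint from $K$. The function
\[
u:=\chi\,t+3\psi
\]
is smooth on $\inte\Pi_+\setminus K$ and equals $t$ near $K'$. It satisfies $u\leq t$ on $K$ and $u\geq3$ on $\partial\Pi_+$.

By Sard's theorem, the restriction of $u$ to $\inte\Pi_+\setminus K$ has a regular value $c\in(2,3)$. The level $u^{-1}(c)$ meets $K$ in $\D_1\times\{c\}$, near which $u=t$. So $u$ is a submersion near this whole level, and
\[
X:=\{p\in\Pi_+\mid u(p)\leq c\}
\]
is a compact five-manifold in $\inte\Pi_+$ with boundary $u^{-1}(c)$. It contains $\D_1\times[1,c]$. By (S-1), $u$ is a collar coordinate near $\partial X$. We apply (Q-3) to the complement of a thin collar, and obtain a Morse function on $X$ with values in $(0,c]$ that agrees with $u$ near $\partial X$. Extending it by $u$, we get a Morse function $v_+$ near the compact set
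\[
F_+:=X\cup K=X\cup(\D_1\times[c,3]).
\]
It equals $t$ near $\D_1\times[c,3]$. At the points of $\inte\Pi\setminus F_+$ that are sufficiently close to $F_+$, the function $v_+=u$ is a smooth submersion. Moreover, $F_+$ is disjoint from $D$.

If $\Sigma$ is adapted near the upper lid, we set $F_+:=\emptyset$ instead. We treat the lower lid symmetrically and obtain $F_-$ and $v_-$. Let $F_0$ be a thin closed collar of $\partial\Pi$ in $\Pi$. The functions $v_\pm$ near $F_\pm$ and $t$ near $F_0$ define a Morse function near the closed subset
\[
F:=(F_+\cup F_-\cup F_0)\cap\inte\Pi
\]
of $\inte\Pi$, with values in $(a,b)$. If $F_0$ is thin enough, then $\Sigma$ is adapted to this function away from $F_+\cup F_-$. Lemma \ref{extend} now gives the desired function $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We use a metric on $U$ for which $f$ is 1-Lipschitz, and choose compact sets $D_0,D_1$ with $D\subset\inte D_0$ and $D_0\subset\inte D_1$.

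The function $f$ has finitely many critical points in $D_1$. Since $\TOP/\Or$ is connected, (T-1) gives an arbitrarily small isotopy, supported in $U\setminus C$, after which $\Sigma$ agrees with a Morse chart near each of those that are not in $C$. Let $C'$ be the union of $C$ and of small closed balls around the critical points in $D_1$, so that the new smoothing is adapted near $C'$. We apply Proposition \ref{almost} in the complement of the critical set, to the trace of $C'$ and to $D_1$ minus the interiors of the balls. We obtain a set $S$, disjoint from $C'$ and made of segments of height less than $\epsilon/2$. For every open $\Omega\supset S$, a further arbitrarily small isotopy supported in $U\setminus C'$ produces a smoothing $\Sigma'$ which is adapted to $f$ near $C'\cup(D_1\setminus\Omega)$.

We prolong the segments of $S$ slightly at both ends, keeping them of height less than $\epsilon/2$ and disjoint from each other and from $C'$. Their interiors meet $\inte D_1$ in a union of disjoint open arcs, finitely many of which cover $S\cap D_0$. Each of these arcs meets $S\cap D_0$ in a compact set. Hence there are finitely many disjoint vertical segments in $\inte D_1\setminus C'$ whose interiors cover $S\cap D_0$, and none of whose end-points is in $S\cap D_0$. We thicken them to disjoint boxes $\Pi_i\subset\inte D_1\setminus C'$. If these are thin enough, then $S$ meets $\Pi_i$ only in its axis, and each lid is disjoint either from $S$ or from $D_0$.

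The following compact sets are thus disjoint from $S$: the set $D_0\setminus\bigcup_i\inte\Pi_i$, the closure of the complement of the core in each $\Pi_i$, and each lid that meets $D_0$. We choose $\Omega$ disjoint from all of them. Then $\Sigma'$ is adapted to $f$ near these sets, and Lemma \ref{cap} applies to each $\Pi_i$ and to $D_0$. We obtain a deformation from $f$ to a function $g$ to which $\Sigma'$ is adapted near $C\cup D_0$. It is supported in the boxes and changes values by less than $\epsilon/2$. When $n\geq6$ there are no boxes and $g=f$.

Finally, write $\Sigma'=h_1^*\Sigma$, where $h_s$ is the composition of the isotopies we have used. We can arrange that it moves points by less than $\epsilon/2$ and that $h_1^{-1}(D)\subset D_0$. We continue our deformation by the path $g\circ h_s^{-1}$, which stays within $\epsilon$ of $f$. The original smoothing $\Sigma$ is adapted to $g\circ h_1^{-1}$ near $h_1(C\cup D_0)\supset C\cup D$.
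\end{proof}

\section{Proof of the main theorems}
\label{finalsec}

In this section $M$ is a manifold of dimension $n\geq5$.

\begin{prop}
\label{connect}
Let $f_0,f_1$ be Morse functions on $M$ that agree outside of a compact set, and let $\alpha,\beta$ be continuous functions with $\alpha<f_i<\beta$ for $i=0,1$. Then there is a deformation $f_s$ from $f_0$ to $f_1$ with $\alpha<f_s<\beta$.
\end{prop}

\begin{proof}
Suppose that $f_0=f_1$ near a closed set $A$. Let $D$ be a compact subset of a relatively compact chart $U$, and let $\Sigma$ be the smoothing of $U$ given by this chart. We claim that, after deforming both functions within the given bounds, they agree near $A\cup D$. The proposition follows from finitely many applications of this claim, starting from a set $A$ whose complement is relatively compact.

Let $O\supset A$ be an open set on which $f_0=f_1$, and let $A'\subset O$ be a closed neighborhood of $A$. Choose compact sets $D',D''\subset U$ with $D\subset\inte D'$ and $D'\subset\inte D''$. We first apply Theorem \ref{local} in the manifold $U\cap O$ to the compact set $A'\cap D''$, and perform the resulting deformation on both functions. They still agree on $O$, and now $\Sigma$ is adapted to both of them near $A'\cap D''$.

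Next we apply Theorem \ref{local} to each function separately, in the manifold $\inte D''$, with the closed set $A'\cap\inte D''$ and the compact set $D'$. The two functions still agree near $A'$, and $\Sigma$ is adapted to both of them near $D'$. All these deformations can be taken so small that the bounds are preserved.

Let $\chi$ be a smooth function with values in $[0,1]$ and compact support in $\inte D'$ which equals 1 near $D$. The function
\[
g:=f_0+\chi\,(f_1-f_0)
\]
satisfies the bounds and is smooth on $\inte D'$. It agrees with $f_1$ near $A'\cup D$ and with $f_0$ outside of the support of $\chi$. A small smooth perturbation supported in $\inte D'\setminus(A'\cup D)$ makes it a Morse function. By (C) we can deform $f_0$ to $g$ within the bounds, which proves the claim.
\end{proof}

\begin{prop}
\label{dense}
Let $u:M\to\R$ be a continuous function which is Morse outside of a compact set. Then $u$ is a uniform limit of Morse functions, each of which agrees with $u$ outside of a compact set.
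\end{prop}

\begin{proof}
We use the same induction and notation as above. Suppose that $u$ is Morse on the open set $O\supset A'$. By Theorem \ref{local}, after a small change in $U\cap O$ it is a smooth Morse function near $A'\cap D''$. By relative smooth approximation, there is a smooth Morse function $v$ on $\inte D''$ which is uniformly close to $u$ and agrees with it near $A'\cap\inte D''$. Then $u+\chi(v-u)$ is close to $u$ and is Morse near $A\cup D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $u_s$ be a path from $f_0$ to $f_1$, for instance the linear one, and let $\epsilon>0$. Choose $0=s_0<\dots<s_r=1$ such that $|u_s-u_{s_i}|<\epsilon/4$ for $s\in[s_i,s_{i+1}]$. By Proposition \ref{dense}, there are Morse functions $g_i$ that agree with $f_0$ outside of a compact set and satisfy $|g_i-u_{s_i}|<\epsilon/4$. We take $g_0=f_0$ and $g_r=f_1$. By Proposition \ref{connect}, $g_i$ and $g_{i+1}$ are joined by a deformation that stays within $\epsilon/2$ of $u_{s_i}$. We parametrize it by $[s_i,s_{i+1}]$. The concatenation of these deformations is a Cerf path from $f_0$ to $f_1$ within $\epsilon$ of $u_s$.
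\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{model}, a Morse function with distinct critical values gives a handle decomposition once we choose regular values that separate them. By (S-1), two choices are related by the move (b). Every handle decomposition arises in this way.

Let $f_0,f_1:W\to[0,1]$ be such functions for the two given decompositions, equal to 0 and 1 precisely on the incoming and on the outgoing boundary. By uniqueness of collars, after an isotopy they agree near $\partial W$. Proposition \ref{connect}, applied to $\inte W$ with $\alpha=0$ and $\beta=1$, gives a Cerf path $f_s$ between them with at most one birth or death at a time.

We can shift the critical values by adding functions $\eta(s)\chi(x)$ in charts of type (ii) or (iii). Here $\chi$ is a smooth bump function that equals 1 near the critical points of the chart, and $\eta$ is small, continuous and supported in its parameter interval. This preserves the local forms. In this way we first move each birth or death off the other critical values. Then, away from births and deaths, we make the critical values piecewise linear in $s$ and in general position. As a result, the critical values are distinct except at finitely many times, at each of which there is exactly one birth, one death, or one crossing of two values.

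By compactness, it remains to compare the decompositions for $s$ near a fixed $s_0$. Let $c$ be a value that $f_{s_0}$ takes at a point of type (ii) or (iii). In the chart of each such point on this level, we take a small closed ball whose boundary is transverse to the level. Fix a small $\delta>0$ and then a small neighborhood $I$ of $s_0$. Outside of the open balls, the map $(p,s)\mapsto(f_s(p),s)$ is a proper submersion over $[c-\delta,c+\delta]\times I$, so it is a trivial bundle by (S-1). The same is true, with no balls removed, over the intervals between these ranges.

Therefore, the levels $f_s^{-1}(c\pm\delta)$ move by an isotopy together with their bicollars, and this isotopy is ambient by \cite{ek71}. The cobordism between them is the union of a product and of the parts inside the balls, on which $f_s$ is given by the smooth models (ii) or (iii). If there is one point of type (ii), this cobordism is a single piece for all $s\in I$. If there are two, it consists of two handles with disjoint attaching regions, and passing $s_0$ is the move (c). If the point is of type (iii), the cobordism is a product on one side of $s_0$ and consists of the standard cancelling pair on the other, which is the move (d).
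\end{proof}

\appendix

\section{Two Morse functions on a four-manifold that are joined by no Cerf path}
\label{four}

In dimension four the levels have essentially unique smooth structures, so a topological Morse function retains smooth information.

\begin{prop}
Let $\Sigma_0,\Sigma_1$ be smoothings of a closed four-manifold $M$ that are adapted to Morse functions $f_0$ and $f_1$, respectively. If there is a Cerf path from $f_0$ to $f_1$, then $\Sigma_0$ and $\Sigma_1$ extend to a smoothing of $Y:=M\times[0,1]$.
\end{prop}

\begin{proof}
We may assume that the path is stationary near $s=0$ and $s=1$. Let $Y_0$ be a corresponding open collar of $\partial Y$, with the product smoothings. The points of type (ii) or (iii) form a compact locally flat one-manifold $\Gamma\subset Y$, whose boundary lies in $\partial Y$.

On $Y\setminus\Gamma$ the map $(p,s)\mapsto(f_s(p),s)$ is a submersion, so the tangent microbundle is stably equivalent to the three-dimensional microbundle along the fibers. By Hatcher's theorem \cite{hat83}, $B\Or(3)\to B\TOP(3)$ is a homotopy equivalence. The latter microbundle has therefore an essentially unique vector bundle structure, which we take to be the given one on $Y_0\setminus\Gamma$. We obtain a stable lift on $Y':=(Y\setminus\Gamma)\cup Y_0$.

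Since $Y$ has dimension five, the only obstruction to extending the smoothing from a neighborhood of $\partial Y$ is the Kirby--Siebenmann class in $H^4(Y,\partial Y;\Z/2)$, see \cite[Essay IV, 10.1]{ks77}. It is the image of the obstruction in $H^4(Y,Y';\Z/2)$ to extending our lift. By the Thom isomorphism, the latter group has one summand $\Z/2$ for each circle in $\Gamma$, which is detected on any small transverse four-disk. We take this disk in a chart of type (ii). In such a chart the fibers are smooth, so by uniqueness our lift is homotopic to the one given by the chart, which extends over the disk. Hence the obstruction vanishes.
\end{proof}

Cappell and Shaneson \cite{cs76} constructed a smooth manifold which is homotopy equivalent to $\R\mathrm{P}^4$ but not smoothly $s$-cobordant to it. This manifold is homeomorphic to $\R\mathrm{P}^4$, see \cite{hkt94}. We thus have two smoothings of $\R\mathrm{P}^4$ that do not extend to $\R\mathrm{P}^4\times[0,1]$. By the above proposition, a smooth Morse function for the first one and a smooth Morse function for the second one are joined by no Cerf path.

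\end{document}
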